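\documentclass[12pt,reqno]{article}
\usepackage{amsmath,amsfonts,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}{Proposition}[section]
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\BZ}{\mathbb{Z}}
\newcommand{\BP}{\mathbb{P}}
\newcommand{\BE}{\mathbb{E}}
\newcommand{\eps}{\varepsilon}
\newcommand{\lr}{\leftrightarrow}
\newcommand{\con}[1]{\overset{#1}{\longleftrightarrow}}
\newcommand{\hPhi}{\widehat{\Phi}}

\begin{document}

\title{No percolation at criticality for discrete-time random sequential
adsorption and other pattern models}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Particles arrive at the sites of $\BZ^d$ at independent random times, and a
particle is kept unless a neighbouring site is already occupied. We show that
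when there are finitely many time steps, the percolation probabilities of the
even and odd phases are continuous functions of the parameters in every
dimension $d\geq 2$. In particular, neither phase percolates on its critical
surface. The same holds for every lattice-symmetric model whose clusters are
built from bounded patterns, each declared open by an increasing function of
independent finite-valued labels at its own sites. Such models generally lack
the spatial Markov property behind the recent proofs for Bernoulli percolation.
Our main tool is a gluing inequality for arbitrary increasing events, which
settles a conjecture of Flammant.
\end{abstract}
\textbf{Key words:} Dependent percolation, random sequential adsorption,
continuity of the phase transition, gluing inequality
\newline
\textbf{MSC:} 60K35, 82B43

\section{Introduction}
\label{secintro}

In random sequential adsorption (RSA), particles fall one after another onto a
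substrate, and each sticks for good unless an earlier one is in its way; see
\cite{Evans}. In the version on $\BZ^d$, each site $x$ has an arrival time
$t_x$. At that time $x$ becomes {\em occupied}, unless one of its $2d$
neighbours is occupied already, in which case $x$ is {\em blocked}. In the
final state, the occupied even sites and blocked odd sites form the
{\em even phase} and are coloured black. The remaining sites form the
{\em odd phase} and are coloured white. In the {\em enhanced} model there is
also a {\em diamond} site at the centre of each unit cube, adjacent to its
$2^d$ corners. Each diamond is independently black with probability $p$, and
white otherwise.

Let $T_x$, $x\in\BZ^d$, be independent exponential variables, of rate $\lambda$
for even $x$ and rate $1$ for odd $x$. For $d=2$ and $t_x=T_x$, percolation of
the even phase was studied by Penrose and Rosoman \cite{PR}. Daniels and
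Penrose \cite{DP} then described the critical surface in $(\lambda,p)$-space,
and showed that neither phase percolates at its threshold. Their proof is
planar, as are the later results of this kind in \cite{AABT,Baldasso}.

For $3\leq d\leq 10$ the corresponding question was open until recently even
for Bernoulli percolation. Kozma and Nitzan \cite{KN} reduced it to the gluing
inequality
\begin{equation}
\label{eqKN}
\BP[o\lr b]\geq \BP[o\lr A]\,\min_{a\in A}\BP[a\lr b]
\end{equation}
on finite graphs. This was proved in 2026 \cite{Leder,OpenAI}; see
\cite{BR,Gouere,Jorritsma} for expositions. The inequality also holds for
independent hyperedges \cite{OpenAI} and for the random-cluster model
\cite{JLS}, and it has been applied to long-range percolation \cite{Pei}. All
these proofs use a Markov property: given one cluster, the rest of the
configuration is the same model on the remaining graph. RSA has no such
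property. An even site bordering a black cluster must be blocked by at least
one of its other neighbours, and this condition correlates sites outside the
cluster.

We treat RSA in discrete time, with an arbitrarily fine mesh. Fix $q\in\N$ and
set
\begin{equation}
\label{eqtimes}
t_x=\begin{cases}
\min(\lceil qT_x\rceil,\,q^2) & \mbox{for odd } x,\\
\min(\lceil qT_x\rceil,\,q^2+1)-\frac12 & \mbox{for even } x.
\end{cases}
\end{equation}
Thus the two sublattices take turns, and as $q\to\infty$ the final state
converges locally to that of the continuous-time model. Let
$\theta^+(\lambda,p)$ and $\theta^-(\lambda,p)$ be the probabilities that the
origin lies in an infinite black, respectively white, component. Put
\[
\lambda_c^+(p):=\inf\{\lambda:\theta^+(\lambda,p)>0\},\qquad
\lambda_c^-(p):=\sup\{\lambda:\theta^-(\lambda,p)>0\}.
\]

\begin{theorem}
\label{thRSA}
Let $d\geq2$ and $q\in\N$, and consider enhanced RSA with arrival times
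\eqref{eqtimes}.

(i) The functions $\theta^+$ and $\theta^-$ are continuous on
$(0,\infty)\times[0,1]$.

(ii) For each $p\in[0,1]$ both thresholds lie in $(0,\infty)$, and
$\theta^+(\lambda_c^+(p),p)=\theta^-(\lambda_c^-(p),p)=0$.

(iii) If either phase percolates, then it percolates within
$\R^2\times[-n,n]^{d-2}$ for some $n$.
\end{theorem}

This is a special case of a general result. Let $\Gamma$ be the group of
isometries of $\R^d$ generated by integer translations, permutations of
coordinates and sign changes. A {\em pattern model} consists of the following
data, all invariant under $\Gamma$:
\begin{itemize}
\item a locally finite set $V\subset\R^d$ of {\em sites};
\item a family of subsets $K\subset V$, called {\em patterns}, with
$\ell^\infty$-diameter at most some constant $r\geq1$;
\item for each pattern $K$, a non-empty increasing set
$\mathcal E_K\subset\{0,1,\ldots,L\}^K$, where $L\in\N$ is fixed.
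\end{itemize}
A {\em chain} is a finite sequence of patterns, each meeting the next. We
assume that any two sites are joined by a chain. Each site $v$ receives an
independent label $\xi_v\in\{0,\ldots,L\}$ with law $\mu_v$, where
$\mu=(\mu_v)$ is $\Gamma$-invariant. The pattern $K$ is {\em open} if
$(\xi_v)_{v\in K}\in\mathcal E_K$, and {\em clusters} are formed by chains of
open patterns. Let $\theta_v(\mu)$ be the probability that $v$ lies in an
infinite cluster. We say that $\mu$ {\em percolates} if $\theta_v(\mu)>0$ for
some $v$, and that $\mu$ is {\em positive} if $\mu_v(L)>0$ for all $v$. There
are finitely many orbits of sites, so $\mu$ ranges over a finite product of
simplices.

\begin{theorem}
\label{thmain}
Consider a pattern model in dimension $d\geq2$, and let $\mu$ be positive.

(i) For each site $v$, the function $\theta_v$ is continuous at $\mu$.

(ii) If $\mu$ percolates, then there is $n$ such that every law close enough to
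$\mu$ percolates using only patterns in $\R^2\times[-n,n]^{d-2}$.
\end{theorem}

The main ingredient is a version of \eqref{eqKN} in which the events
$\{a\lr b\}$ are replaced by arbitrary increasing events. For graphs this was
conjectured by Flammant \cite[Conjecture 2.2]{Flammant}, who proved it for
planar graphs with $o$ and $A$ on a common face. In {\em hyperedge percolation}
one is given finitely many subsets of a finite vertex set. Each is open
independently, with its own probability, and an open hyperedge connects all of
its vertices.

\begin{theorem}
\label{thglue}
There is a function $\varphi:(0,1)\to[0,1]$, with $\varphi(\delta)\to1$ as
$\delta\downarrow0$, that has the following property. In any hyperedge
percolation, let $O$ and $A$ be sets of vertices, and let $E_a$, $a\in A$, be
increasing events of probability at least $1-\delta$. Then
\[
\BP\Big[\bigcup_{a\in A}\big(\{O\lr a\}\cap E_a\big)\Big]\geq
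\varphi(\delta)\,\BP[O\lr A].
\]
\end{theorem}

We expect Theorem \ref{thRSA} to hold in continuous time as well, but we have
not proved this. There the patterns are unbounded, and the constants in
Proposition \ref{propglue} below depend on their diameter.

The argument runs as follows. To prove Theorem \ref{thglue} we explore the
cluster of $O$ one hyperedge at a time, and follow the set function
$B\mapsto-\log\BP[O\nleftrightarrow B]$. Its upward drift pays for the harm
that the exploration does to the events $E_a$. For a pattern model we then
reveal the labels in a bounded number of rounds, chosen so that each round,
given all the others, is a hyperedge percolation. What must be passed from one
round to the next is that some site of the cluster still has a high
{\em conditional probability} of reaching its goal. This is an increasing event
but not a connection event, which is why \eqref{eqKN} does not suffice. We
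finish with a renormalisation adapted from \cite{KN}, which goes back to
\cite{BGN,GM}. We never use \eqref{eqKN}. Bernoulli site and bond percolation
are pattern models, so the paper contains a short independent proof that they
do not percolate at criticality.

Many other dependent models fit Theorem \ref{thmain}. One is the set of sites
infected after $t$ steps of $j$-neighbour bootstrap percolation. Here the
patterns are the connected sets of diameter at most $2t+1$, and $K$ is open if
the dynamics run inside $K$ infects all of $K$ within $t$ steps. Another is the
union of the fully open unit cubes in site percolation, and a third is the set
of bonds lying on open cycles of length at most a given $k\geq4$.

\section{Proof of Theorems \ref{thRSA} and \ref{thmain}}
\label{secproof}

Here we derive the two theorems from a proposition whose proof occupies the
rest of the paper. We first check that RSA is a pattern model. For a finite set
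$W$ of even sites, let $N[W]$ consist of $W$ and its neighbours in $\BZ^d$.
Call $W$ {\em stable} if each odd $y\in N[W]$ has a neighbour $x\in W$ with
$t_x<t_y$.

\begin{lemma}
\label{lemRSA}
If $W$ is stable then $N[W]$ is black. With the times \eqref{eqtimes}, each
occupied even site belongs to a stable $W$ such that $N[W]$ is connected and
has diameter at most $4q^2+2$.
\end{lemma}
\begin{proof}
Let $W$ be stable, and suppose $y$ is an earliest odd site of $N[W]$ to be
occupied. It has a neighbour $x\in W$ with $t_x<t_y$. No neighbour of $x$ is
occupied at time $t_x$, so $x$ becomes occupied and blocks $y$, a
contradiction. Hence $W$ is occupied and its neighbours are blocked.

Conversely, start with $W=\{x_0\}$, where $x_0$ is even and occupied. Whenever
$x\in W$ has a neighbour $y$ with $t_y<t_x$, the site $y$ was blocked by an
occupied even site that arrived before $t_y$; add such a site to $W$. The added
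site is within two steps of $x$ and its time is at most $t_x-1$. So the
procedure ends within distance $2q^2$ of $x_0$, and the resulting set has the
required properties.
\end{proof}

Take as patterns the connected sets $N[W]$ of diameter at most $4q^2+2$, open
when $W$ is stable. Take also the union of any such set with one adjacent
diamond, open when in addition the diamond is black. Order the labels so that
early even arrivals, late odd arrivals and black diamonds are high, and call
the highest label at each site $L$. Each edge of $\BZ^d$ between black sites
contains an occupied even site, so by Lemma \ref{lemRSA} the clusters with more
than one site are exactly the black components with more than one site. After
scaling space by $1/2$ this is a pattern model. Exchanging parities and colours
gives a pattern model for the odd phase.

From now on we work with a general pattern model. Distances are in the
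$\ell^\infty$ norm. We write $B_m(x):=x+[-m,m]^d$ and $B_m:=B_m(0)$, and $X^R$
denotes the closed $R$-neighbourhood of $X\subset\R^d$. We write $X\con{U}Y$ if
some site of $X\cap U$ and some site of $Y\cap U$ are equal, or are joined by a
chain of open patterns contained in $U$. This event is increasing and depends
only on the labels in $U$.

For each $m\in\N$ fix a finite set of sites $Z(m)\supset V\cap B_m$ which is
connected by patterns contained in it. We call its integer translates
{\em seeds}. A seed is {\em full} if all its labels equal $L$. A full seed lies
in one cluster, and if $\mu$ is positive then any seed is full with positive
probability.

Let $\mathrm{Un}(m,M)$ be the event that all sites of $B_m$ that are connected
within $B_M$ to $B_M\setminus B_{M-r}$ are connected to each other within
$B_M$.

\begin{lemma}
\label{lemuniq}
Let $\mu$ be positive. For each $m$ we have $\BP_\mu[\mathrm{Un}(m,M)]\to1$ as
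$M\to\infty$. If $\mu$ percolates, then $\BP_\mu[B_m\lr\infty]\to1$ as
$m\to\infty$.
\end{lemma}
\begin{proof}
The labels are ergodic under integer translations, which gives the second
claim. Filling a seed maps events of positive probability to events of positive
probability. It joins all clusters meeting the seed, closes no pattern, and
affects only patterns meeting the seed. This is what the argument of Burton and
Keane \cite{BK} requires, so there is almost surely at most one infinite
cluster. Hence $\mathrm{Un}(m,M)$ almost surely holds for all large $M$.
\end{proof}

The following two propositions are proved in Sections \ref{secrounds} and
\ref{secrenorm}. The first carries Theorem \ref{thglue} over to pattern models,
and is the main input to the second.

\begin{proposition}
\label{propglue}
For each pattern model there is $k\in\N$ such that the following holds. Let the
labels be independent, with arbitrary laws. Let $U$ be bounded, let $O$ and $A$
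be sets of sites in $U$, and let $E_a$, $a\in A$, be increasing events,
determined by the labels in $U$, of probability at least $1-\delta$. Then
\[
\BP\Big[\bigcup_{a\in A}\big(\{O\con{U}a\}\cap E_a\big)\Big]\geq
\varphi\big(\delta^{1/(k+1)}\big)^k\;\BP[O\con{U}A].
\]
\end{proposition}

\begin{proposition}
\label{propstable}
Suppose $\mu$ is positive and percolates, and let $\eps>0$. Then there are
$m,n\in\N$ such that for every $\mu'$ close enough to $\mu$, with
$\BP_{\mu'}$-probability at least $1-\eps$ the box $B_m$ meets an infinite
cluster of open patterns contained in $\R^2\times[-n,n]^{d-2}$.
\end{proposition}

\begin{proof}[Proof of Theorem \ref{thmain}]
Part (ii) is contained in Proposition \ref{propstable}. The function $\theta_v$
is a decreasing limit of probabilities of local events, so it is upper
semicontinuous. This gives (i) when $\theta_v(\mu)=0$.

Suppose $\theta_v(\mu)>0$, and let $\eps>0$. Take $m$ from Proposition
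\ref{propstable}, enlarged if necessary so that $v\in B_m$. Take $M>m+r$ with
$\BP_\mu[\mathrm{Un}(m,M)]>1-\eps$. For $\mu'$ near $\mu$,
\[
\theta_v(\mu')\geq
\BP_{\mu'}\big[\{v\con{B_M}B_M\setminus B_{M-r}\}\cap\mathrm{Un}(m,M)\big]
-\BP_{\mu'}[B_m\nleftrightarrow\infty].
\]
The first term is continuous in $\mu'$ and exceeds $\theta_v(\mu)-\eps$ at
$\mu$. The second is at most $\eps$. So $\theta_v$ is also lower semicontinuous
at $\mu$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thRSA}]
We consider the even phase; the odd phase is treated in the same way. The law
of the labels is continuous in $(\lambda,p)$, and is positive when $p>0$. So
(i) and (iii) follow from Theorem \ref{thmain} when $p>0$. For $p=0$, apply
that theorem to the model without diamonds. Lower semicontinuity at
$(\lambda,0)$ then follows from $\theta^+(\lambda',p')\geq\theta^+(\lambda',0)$,
and upper semicontinuity holds everywhere.

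The colours of the sites of $\BZ^d$ are finitely dependent. Each is black with
probability tending to $0$ as $\lambda\to0$ and to $1$ as $\lambda\to\infty$.
By comparison with independent percolation \cite{LSS}, the thresholds lie in
$(0,\infty)$. The rest of (ii) follows from (i).
\end{proof}

\section{A gluing inequality for increasing events}
\label{secglue}

In this section we prove Theorem \ref{thglue}. The only correlation inequality
we need is the next lemma. It is a form of the inequalities of van den Berg and
Kahn \cite{vdBK} and of van den Berg, H\"aggstr\"om and Kahn \cite{BHK}, and we
prove it by their method.

\begin{lemma}
\label{lemBHK}
In hyperedge percolation, $u(S,B):=\BP[S\nleftrightarrow B]$ satisfies
\[
u(S,B)\,u(S',B')\leq u(S\cup S',B\cap B')\,u(S\cap S',B\cup B')
\]
for all sets of vertices $S,S',B,B'$.
\end{lemma}
\begin{proof}
We use induction on the number of hyperedges. If no hyperedge meets $S\cap S'$
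or $B\cap B'$, then either the left side is $0$ or the right side is $1$.
Otherwise, by symmetry, we may suppose that a hyperedge $e$ meets $S\cap S'$.
Let $\pi_0$ and $\pi_1$ be the probabilities that $e$ is closed and open. Put
$e^0:=\emptyset$ and $e^1:=e$, and let $u^-$ refer to the model without $e$.
Then $u(S,B)=\sum_i\pi_i\,u^-(S\cup e^i,B)$, and likewise for the other three
terms. By the inductive hypothesis and monotonicity, for $i,j\in\{0,1\}$,
\begin{multline*}
u^-(S\cup e^i,B)\,u^-(S'\cup e^j,B')\\
\leq u^-(S\cup S'\cup e^{i\vee j},B\cap B')\,
u^-((S\cap S')\cup e^{i\wedge j},B\cup B').
\end{multline*}
Since $\pi_i\pi_j=\pi_{i\vee j}\pi_{i\wedge j}$, the four functions theorem
\cite{AD} completes the induction.
\end{proof}

Let $O$, $A$ and the increasing events $E_a$ be given, for the moment with no
assumption on their probabilities. A hyperedge with probability in $(0,1)$ can
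be replaced by several parallel copies of smaller probability, and the events
$E_a$ remain increasing. So we may assume that each hyperedge is open either
surely or with probability at most $1/4$.

Let $C$ be the set of vertices connected to $O$, including $O$ itself. Fix
$\eta\in(0,1)$. For $a\in A$ and $B\subset A$ define
\[
h(a):=\BP[E_a^c],\qquad
f:=\BP[E_a\mbox{ fails for all }a\in C\cap A],\qquad
\Phi(B):=-\log\BE\,\eta^{|C\cap B|}.
\]
If we attach a new vertex to each $a\in A$ by an edge which is closed with
probability $\eta$, then $e^{-\Phi(B)}$ is the probability that $O$ is not
connected to the new vertices attached to $B$. Lemma \ref{lemBHK} with $S=S'$
therefore shows that $\Phi$ is submodular. It is also finite and nondecreasing,
with $\Phi(\emptyset)=0$.

For $\psi:A\to[0,\infty)$ let
$\hPhi(\psi):=\int_0^\infty\Phi(\{\psi>t\})\,dt$, the Lov\'asz extension of
$\Phi$ \cite{Lovasz}. Given an ordering $a_1,a_2,\ldots$ of $A$, put
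$A_i:=\{a_1,\ldots,a_i\}$ and $w_i:=\Phi(A_i)-\Phi(A_{i-1})\geq0$.
Submodularity gives $\sum_{i:a_i\in B}w_i\leq\Phi(B)$ for every $B$. Hence
\begin{equation}
\label{eqgreedy}
\hPhi(\psi)\geq\sum_iw_i\,\psi(a_i),
\end{equation}
with equality when $\psi(a_i)$ is nonincreasing in $i$.

The next two lemmas are proved by induction on the number of hyperedges, using
the following step. Suppose a hyperedge $e$ meets $O$. If $e$ is surely open,
we delete it and replace $O$ by $O\cup e$, which changes none of $h$, $f$ and
$\Phi$. Otherwise $e$ is open with some probability $p\leq1/4$. Given its state
$b\in\{0,1\}$, we have a problem of the same kind with $e$ deleted and with
source $O$ if $b=0$, or $O\cup e$ if $b=1$. We mark the quantities of this
problem by a superscript $b$, and write $\BE_b$ for the average over $b$. Then
\begin{equation}
\label{eqmart}
\BE_b\,f^b=f,\qquad \BE_b\,h^b=h,\qquad h^1\leq h\leq h^0,\qquad
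\BE_b\,e^{-\Phi^b}=e^{-\Phi}.
\end{equation}
Set $I(B):=1-e^{\Phi^0(B)-\Phi^1(B)}\in[0,1)$. Lemma \ref{lemBHK}, applied with
$S=O$, $S'=O\cup e$ and nested targets, shows that $I(B)$ is nondecreasing in
$B$. We have $\Phi=\Phi^0-\log(1-pI)$ and $\Phi^1=\Phi^0-\log(1-I)$. So for any
ordering of $A$, writing $J_i$ for the interval $(I(A_{i-1}),I(A_i)]$,
\begin{equation}
\label{eqw}
w_i=w_i^0+\int_{J_i}\frac{p\,dz}{1-pz},\qquad
w_i^1=w_i^0+\int_{J_i}\frac{dz}{1-z}.
\end{equation}
The intervals $J_i$ are disjoint, and $w_i^0\leq w_i\leq w_i^1$.

\begin{lemma}
\label{lemcubic}
We have $\hPhi\big((f-h)_+^3\big)\leq42f(1-f)$.
\end{lemma}
\begin{proof}
If no hyperedge meets $O$, then $C=O$ and $f\leq h(a)$ for every
$a\in O\cap A$. The left side is then zero.

Otherwise take a step as above. Order $A$ so that $x_i:=(f-h(a_i))_+$ is
nonincreasing. Put $\psi:=(f-h)_+^3$, $\psi^b:=(f^b-h^b)_+^3$ and
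$g:=(1-p)|f^1-f^0|$. By \eqref{eqmart} we have $f^1-h^1\geq f-h-g$. Convexity
of $t\mapsto t_+^3$ gives
\[
\BE_b\,\psi^b(a_i)\geq x_i^3,\qquad \psi^1(a_i)\geq x_i^3-3gx_i^2.
\]
Now use \eqref{eqgreedy}, \eqref{eqw} and $1/(1-z)\geq1+z$, to obtain
\[
\BE_b\,\hPhi^b(\psi^b)\geq\sum_iw_i^0x_i^3
+p\sum_i\int_{J_i}(1+z)(x_i^3-3gx_i^2)\,dz.
\]
On the other hand $\hPhi(\psi)=\sum_iw_ix_i^3$. Since $p\leq1/4$, we have
$1+z-1/(1-pz)\geq2z/3$ on $[0,1]$. Therefore
\[
\hPhi(\psi)-\BE_b\,\hPhi^b(\psi^b)\leq
p\sum_i\int_{J_i}\big(6gx_i^2-\tfrac23zx_i^3\big)\,dz.
\]
For $x\in[0,1]$ we have $6gx^2-\frac23zx^3\leq\min(6g,72g^3/z^2)$. The integral
of this bound over $z>0$ is $12\sqrt{12}\,g^2\leq42g^2$. By the inductive
hypothesis,
\[
\hPhi(\psi)\leq42\Big(\BE_b\big[f^b(1-f^b)\big]+p(1-p)(f^1-f^0)^2\Big)
=42f(1-f). \qedhere
\]
\end{proof}

Lemma \ref{lemcubic} already shows that $f$ is small when $h$ is small and
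$\BP[O\lr A]$ is close to $1$. To remove the last condition we continue the
exploration until it holds. Fix $s\in(0,1/2)$, and set
\[
\Lambda:=11/s^3,\qquad \gamma:=s^4/23,\qquad
\chi(a):=(1-s)\big(1-(h(a)/s)^\gamma\big)_+.
\]

\begin{lemma}
\label{lemsharp}
If $\eta\leq e^{-\Lambda}$, then
$1-f\geq(1-2s)\big(1-e^{-\hPhi(\chi)}\big)$.
\end{lemma}
\begin{proof}
If $\Phi(\{h<s\})\geq\Lambda$, then Lemma \ref{lemcubic} gives
$\Lambda(f-s)_+^3\leq11$. So $f\leq2s$, and the claim holds. Suppose instead
that $\Phi(\{h<s\})<\Lambda$. If no hyperedge meets $O$, this forces
$O\cap\{h<s\}=\emptyset$, so $\hPhi(\chi)=0$ and the claim holds again.
Otherwise take a step. By induction and \eqref{eqmart}, it suffices to show
that
\begin{equation}
\label{eqsuper}
\BE_b\,e^{-\hPhi^b(\chi^b)}\leq e^{-\hPhi(\chi)}.
\end{equation}

Order $A$ so that $h(a_i)$ is nondecreasing. In what follows, sums run over the
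$i$ with $h(a_i)<s$, so that $\sum w_i<\Lambda$. Put
$y_i:=(h(a_i)/s)^\gamma$ and $y_i^b:=(h^b(a_i)/s)^\gamma$. For both values of
$b$ we have $(w_i^b-w_i)(y_i^b-y_i)\leq0$. Hence by \eqref{eqgreedy},
\[
\frac{\hPhi^b(\chi^b)}{1-s}\geq\sum w_i^b(1-y_i^b)
\geq\sum w_i^b(1-y_i)-\sum w_i(y_i^b-y_i).
\]
With $c_i:=(1-s)w_i/s$, H\"older's inequality bounds the left side of
\eqref{eqsuper} by
\begin{equation}
\label{eqholder}
\Big(\BE_b\,e^{-\sum w_i^b(1-y_i)}\Big)^{1-s}
\Big(\BE_b\,e^{\sum c_i(y_i^b-y_i)}\Big)^{s}.
\end{equation}

Summation by parts gives $\sum w_i^b(1-y_i)=\sum\alpha_i\Phi^b(A_i)$, where the
$\alpha_i$ are nonnegative, do not depend on $b$, and have sum at most $1$. By
H\"older's inequality and \eqref{eqmart}, the first factor in \eqref{eqholder}
is at most $\exp(-(1-s)\sum\alpha_i\Phi(A_i))=e^{-\hPhi(\chi)}$.

For the second factor, consider $G(t):=\exp(\sum c_it_i^\gamma)$ with all
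$t_i\in[0,2]$. By the Cauchy--Schwarz inequality, its second derivative in
direction $v$ at an interior point is at most
\[
\gamma\,G(t)\Big(\sum c_it_i^{\gamma-2}v_i^2\Big)
\Big(\gamma\sum c_it_i^\gamma-(1-\gamma)\Big).
\]
This is nonpositive, because $\sum c_it_i^\gamma\leq2\Lambda/s=22/s^4$. So $G$
is concave. Since $h^b(a_i)/s\leq4/3$ and $\BE_b\,h^b=h$, Jensen's inequality
shows that the second factor is at most $1$. This proves \eqref{eqsuper}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thglue}]
If $h\leq\delta$ on $A$, then $\chi\geq c:=(1-s)(1-(\delta/s)^\gamma)_+$. Hence
\[
1-e^{-\hPhi(\chi)}\geq1-e^{-c\Phi(A)}\geq c\big(1-e^{-\Phi(A)}\big).
\]
As $\eta\downarrow0$ we have $1-e^{-\Phi(A)}\to\BP[O\lr A]$. By Lemma
\ref{lemsharp} the theorem holds with
\[
\varphi(\delta):=\sup_{0<s<1/2}(1-2s)(1-s)\big(1-(\delta/s)^{s^4/23}\big)_+ ,
\]
and this tends to $1$ as $\delta\downarrow0$.
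\end{proof}

\section{Proof of Proposition \ref{propglue}}
\label{secrounds}

Write each label as $\xi_v=\max_{1\leq i\leq L}i\beta_{v,i}$, where the
$\beta_{v,i}$ are independent bits and
$\BP[\beta_{v,i}=1]=\BP[\xi_v=i]/\BP[\xi_v\leq i]$, with $0/0:=0$. Increasing
functions of the labels are increasing in the bits. Partition $V$ into finitely
many sets, each having its sites at mutual distance greater than $r$. For each
such set and each $i$, the bits $\beta_{v,i}$ with $v$ in that set form a
{\em class}. Number the classes $1,\ldots,k$. The number $k$ depends only on
the pattern model, and each pattern involves at most one bit of each class.

Fix $j$, and condition on all bits outside class $j$. We claim that connections
within $U$ are then those of a hyperedge percolation. The patterns in $U$ that
are open when all bits of class $j$ vanish are hyperedges of probability one.
To the bit $\beta_{v,i}$ of class $j$, with $v\in U$, we assign the union of
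$\{v\}$ and those patterns in $U$ that contain $v$ and are open when this bit
equals $1$. This set does not depend on the other bits of the class. The
patterns forming it all contain $v$, so opening them has the same effect as
opening their union. This proves the claim.

For $0\leq j\leq k$, let $h_j(a)$ be the probability of $E_a^c$ given the first
$j$ classes, obtained by integrating out the others. It is a decreasing
function of the bits. Put $\rho:=\delta^{1/(k+1)}$ and
\[
A^{(j)}:=\{a\in A:h_j(a)\leq\rho^{\,k+1-j}\}.
\]
Then $A^{(0)}=A$, and $A^{(k)}$ is the set of $a$ for which $E_a$ occurs.

Given the bits outside class $j$, the set $A^{(j-1)}$ is determined. For
$a\in A^{(j-1)}$ the event $\{a\in A^{(j)}\}$ is increasing in the bits of
class $j$. Since $h_j(a)$ has conditional mean $h_{j-1}(a)$, Markov's
inequality shows that this event has conditional probability at least $1-\rho$.
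Applying Theorem \ref{thglue} and averaging, we obtain
\[
\BP[O\con{U}A^{(j)}]\geq\varphi(\rho)\,\BP[O\con{U}A^{(j-1)}].
\]
Combining these $k$ inequalities gives the result. \qed

\section{Extending connections}
\label{secextend}

In this section and the next, $\mu$ is positive and percolates. Our estimates
must survive conditioning on labels revealed earlier, so we allow the following
generality. Given a product law $\BP$ for the labels, call a triple of sets
$(U,O,X)$ {\em $R$-admissible} if $U$ is bounded,
$X^{2R}\subset U\setminus O$, and each label $\xi_v$ with $v\in X^{2R}$ has law
$\mu_v$. The other labels may have any laws, for instance deterministic ones.
In Lemmas \ref{lemseed} and \ref{lemextend} all connections are within $U$, and
all bounds are uniform over $\BP$ and over admissible triples.

\begin{lemma}
\label{lemseed}
Let $m\in\N$ and $\eps>0$. For all large $R$ and all $R$-admissible $(U,O,X)$,
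the following event has probability at most $\eps$: $O\lr X$, but $O$ is not
connected to any full seed $x+Z(m)$ with $x\in X^{R/2}\cap\BZ^d$.
\end{lemma}
\begin{proof}
Call this event $F$. Below, $x$ and $y$ range over $X^{R/2}\cap\BZ^d$. Write
$Z_x:=x+Z(m)$; for large $R$ these seeds lie in $X^{2R}$. Let $\kappa>0$ be the
probability that a seed is full. Choose $\rho\in\N$ so that $Z_x$ and $Z_y$ are
at distance more than $r$ whenever $|x-y|>\rho$.

Let $H_x$ be the event that $Z_x$ is full and connected to $O$, while no full
$Z_y$ with $|x-y|>\rho$ is joined to $O$ by an open chain avoiding $Z_x$.
Filling $Z_x$ maps $F\cap\{O\lr Z_x\}$ into $H_x$, so
$\BP[H_x]\geq\kappa\,\BP[F\cap\{O\lr Z_x\}]$.

If $|x-y|>\rho$, then $H_x$ and $H_y$ are disjoint. Indeed, a shortest open
chain from $O$ to $Z_x\cup Z_y$ reaches one of these seeds and avoids the
other. Hence
\[
\sum_x\BP[F\cap\{O\lr Z_x\}]\leq\kappa^{-1}\sum_x\BP[H_x]
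\leq\kappa^{-1}(2\rho+1)^d.
\]
A chain from $O$ to $X$ crosses $X^{R/2}\setminus X$ in steps of length at most
$r$. For large $R$ it therefore meets $Z_x$ for at least $cR$ values of $x$,
where $c=c(r)>0$. Thus $\BP[F]\leq(2\rho+1)^d/(\kappa cR)$.
\end{proof}

The next lemma plays the part of the extension step in \cite{KN}. It is
important that $\delta$ does not depend on $m$.

\begin{lemma}
\label{lemextend}
For each $\eps\in(0,1)$ there is $\delta=\delta(\eps)\in(0,\eps]$ such that for
every $m\in\N$, the following holds for all large $R$. Let $(U,O,X)$ be
$R$-admissible and let $T\subset\R^d$. Suppose that
$\BP[O\lr X]\geq1-\delta$, and that
\[
\BP[B_m(y)\lr T\setminus B_R(y)]\geq1-\delta
\qquad\mbox{for all } y\in X^R\cap\BZ^d.
\]
Then $\BP[O\lr T]\geq1-\eps$.
\end{lemma}
\begin{proof}
Choose $\delta_0>0$ so that the factor in Proposition \ref{propglue}, with
$2\delta_0$ in place of $\delta$, is at least $1-\eps/2$. Choose $m_0$ with
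$\BP_\mu[B_{m_0}\nleftrightarrow\infty]\leq\delta_0$. Let $\kappa$ be the
probability that $Z(m_0)$ is full, and let $Q:=(L+1)^{|Z(m_0)|}$. Choose $N$
and then $\delta$ so that
\[
(1-\kappa)^N\leq\eps/8,\qquad \delta\,(1+2Q^N/\delta_0)\leq\eps/4.
\]
Now let $m$ be given. Increasing $m$ weakens the hypothesis, so we may assume
$m\geq m_0$. By Lemma \ref{lemuniq}, choose $M>m+r$ with $Z(m_0)\subset B_M$
and $\BP_\mu[\mathrm{Un}(m,M)]\geq1-\delta$. Fix an integer $\ell>2M+r$, and
let $R\geq2\ell$ be large.

From here on, a seed means one of the sets $Z_y:=y+Z(m_0)$ with
$y\in X^R\cap\ell\BZ^d$. No pattern meets two seeds. Let $\zeta$ denote the
labels on all the seeds.

{\em Step 1: most full seeds are likely to reach $T$.} Suppose $Z_y$ is full.
Then all its sites are connected to $T$ unless one of the following happens:
\begin{enumerate}
\item[(a)] $B_{m_0}(y)$ is not connected within $B_M(y)$ to
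$B_M(y)\setminus B_{M-r}(y)$;
\item[(b)] the translate of $\mathrm{Un}(m,M)$ to $y$ fails, or
$B_m(y)\nleftrightarrow T\setminus B_R(y)$.
\end{enumerate}
Event (a) is decreasing and involves no other seed. So given $\zeta$, with
$Z_y$ full, it has probability at most $\delta_0$. Call $Z_y$ {\em bad} if the
conditional probability of (b) given $\zeta$ exceeds $\delta_0$. By Markov's
inequality each seed is bad with probability at most $2\delta/\delta_0$.

Let $A$ be the union of the seeds that are full and not bad. Apply Proposition
\ref{propglue} conditionally on $\zeta$, with $E_a=\{a\lr T\}$. This gives
\begin{equation}
\label{eqOA}
\BP[O\lr T]\geq(1-\eps/2)\,\BP[O\lr A].
\end{equation}

{\em Step 2: $O$ reaches a full seed.} For $x\in X^{R/2}\cap\BZ^d$, the set
$x+Z(\ell+M)$ contains some $Z_y$. So by Lemma \ref{lemseed}, for large $R$ the
set $O$ is connected to a full seed with probability at least
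$1-\delta-\eps/8$.

{\em Step 3: the first full seed found is rarely bad.} Condition on the labels
off the seeds, and inspect the seeds one at a time, as follows. Call an
uninspected seed a {\em candidate} if, were it full, it would be joined to $O$
by an open chain avoiding all other uninspected seeds. This is decided by the
labels known so far. Inspect the first candidate in some fixed order, and
repeat until a full seed is found or no candidate is left.

If $O$ is connected to an uninspected seed, then a candidate exists: take a
shortest open chain from $O$ to the uninspected seeds, and note that its last
pattern meets just one of them and stays open if that one is filled. So on the
event in Step 2, the procedure ends by finding a full seed, and that seed is
connected to $O$.

Each inspected seed is full with conditional probability $\kappa$. So more than
$N$ inspections are made with probability at most $(1-\kappa)^N$. Each
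inspection has at most $Q$ outcomes, so the seeds that could be among the first
$N$ inspected form a set of size at most $Q^N$. This set is determined by the
labels off the seeds, and is therefore independent of $\zeta$. It contains a
bad seed with probability at most $2Q^N\delta/\delta_0$. Altogether
$\BP[O\lr A]\geq1-\eps/2$, and \eqref{eqOA} completes the proof.
\end{proof}

We can now steer connections through any fixed macroscopic region.

\begin{lemma}
\label{lemsteer}
Let $\Omega\subset\R^d$ be bounded, open and connected. Let $\Xi\subset\Omega$
be compact, and let $\Theta\subset\Omega$ be open and non-empty. For each
$\eps\in(0,1)$ there is $m$ such that for all large $n$,
\[
\BP_\mu[B_m(x)\con{n\Omega}n\Theta]\geq1-\eps
\qquad\mbox{for all } x\in n\Xi\cap\BZ^d.
\]
\end{lemma}
\begin{proof}
By a {\em facet} of $B_s$ we mean one of the $d2^d$ images of
$[s-r,s]\times[0,s]^{d-1}$ under the symmetries of the cube. Facets of $B_s(y)$
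are defined by translation. If $s\geq m+r$ and $B_m\lr\infty$, then $B_m$ is
connected within $B_s$ to some facet. By symmetry and the Harris inequality,
each facet $F$ satisfies
\begin{equation}
\label{eqsqrt}
\BP_\mu[B_m\con{B_s}F]\geq
1-\BP_\mu[B_m\nleftrightarrow\infty]^{1/(d2^d)}.
\end{equation}

Put $s:=\lfloor\alpha n\rfloor$, where $\alpha>0$ is small. By compactness, and
since $d\geq2$, we can fix $\alpha$ and $N$ so that the following holds for
large $n$ and all $x\in n\Xi\cap\BZ^d$. There is a nearest-neighbour path
$z_0,\ldots,z_l$ in $\BZ^d\setminus\{-1,0,1\}^d$, with $l\leq N$ and
$z_0=(2,1,\ldots,1)$, such that $B_{4s}(x+sz_i)\subset n\Omega$ for all $i$ and
$B_{2s}(x+sz_l)\subset n\Theta$.

Set $\eps_N:=\eps$ and $\eps_{i-1}:=\delta(\eps_i)$ for $i=N,\ldots,1$. Choose
$m$ so that the right side of \eqref{eqsqrt} is at least $1-\eps_0$. Choose $R$
so that Lemma \ref{lemextend} holds for this $m$ and each of
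$\eps_1,\ldots,\eps_N$. Let $U:=n\Omega$, $O:=B_m(x)$ and
$X_i:=B_{s+i(R+r)}(x+sz_i)$. For large $n$, each $(U,O,X_i)$ is $R$-admissible.

We show by induction that $\BP_\mu[O\con{U}X_i]\geq1-\eps_i$. For $i=0$ this
follows from \eqref{eqsqrt}, because $X_0$ contains a facet of $B_{2s}(x)$. For
the inductive step, let $y\in X_i^R\cap\BZ^d$. Take the facet of $B_s(y)$ that
lies in direction $z_{i+1}-z_i$ and, in each other coordinate, extends from $y$
towards $x+sz_i$. For large $n$ it is contained in $X_{i+1}\setminus B_R(y)$,
and $B_s(y)\subset U$. So \eqref{eqsqrt} and Lemma \ref{lemextend} give the
bound for $i+1$. Finally, $X_l\subset n\Theta$ and $\eps_l\leq\eps$.
\end{proof}

\section{Proof of Proposition \ref{propstable}}
\label{secrenorm}

We compare the model with oriented site percolation on $\BZ_+^2$. As in
\cite{KN}, we keep track of conditional probabilities of connection, and
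restore them at each stage by revealing a corridor layer by layer.

Fix a small $\eps>0$, and let $\delta=\delta(\eps)$ be as in Lemma
\ref{lemextend}. Choose $J$ with $(1-\delta)^J\leq\eps$, and put
$u_j:=4+j/(J+2)$. For $z\in\BZ_+^2$ let $c_z:=(10z_1,10z_2,0,\ldots,0)$. For a
unit vector $e\in\{e_1,e_2\}$, with $y$ ranging over vectors orthogonal to $e$,
define
\begin{align*}
D_z&:=c_z+(-4,4)^d &&\mbox{(the room)},\\
C_{z,e}(j)&:=\{c_z+ue+y: 4\leq u\leq u_j,\ |y|<1\} &&\mbox{(the corridor)},\\
W_{z,e}(j)&:=\{c_z+ue+y: u_j<u\leq6,\ |y|<2\} &&\mbox{(the hall)}.
\end{align*}
The hall continues the corridor, with greater width, up to the room $D_{z+e}$.
We use these sets scaled by a large integer $n$. Let $X_{z,e}(j)$ be the part
of $nC_{z,e}(j)$ within distance $r$ of its far end.

We apply Lemma \ref{lemsteer}, with $\delta$ in place of $\eps$, to the
following triples. For $1\leq j\leq J$ and $e,e'\in\{e_1,e_2\}$, let $\Omega$
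be the interior of $W_{z-e',e'}(j)\cup D_z\cup C_{z,e}(J+2)$. Let $\Xi$ be a
compact neighbourhood in $\Omega$ of the closure of the far end of
$C_{z-e',e'}(j+1)$, and let $\Theta$ be the interior of
$C_{z,e}(J+2)\setminus C_{z,e}(J+1)$. For $z=0$ we omit the hall and take
$\Xi=\{0\}$. Up to translation there are finitely many such triples, so a
single $m$ serves for all of them. Fix $R$ so that Lemma \ref{lemextend} holds
for $\eps$ and $m$. Then take $n$ large, and set $O:=B_m$.

We treat the points $z\in\BZ_+^2$ in order of increasing $z_1+z_2$. The origin
is always treated. Any other $z$ is treated only if some predecessor $z-e'$ was
{\em successful}, in the sense defined below. In that case we choose one such
predecessor, and let $j'$ be the level at which its corridor towards $z$ became
ready. The treatment of $z$ has two stages.

First reveal the labels in $nD_z$ and, if $z\neq0$, in $nW_{z-e',e'}(j')$. Let
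$G$ be the whole region revealed up to now.

Then, for each $e\in\{e_1,e_2\}$, consider the events
\[
H_e(j):=\big\{O\con{G\cup nC_{z,e}(j)}X_{z,e}(j)\big\}.
\]
Reveal $nC_{z,e}(j)$ for $j=1,\ldots,J$ in turn. Stop at the first $j$, if
there is one, for which $H_e(j+1)$ has probability at least $1-\delta$ when the
revealed labels are held fixed and the others are drawn from $\mu$. The
corridor is then {\em ready at level $j$}. We call $z$ successful if both its
corridors become ready. The probability that makes a corridor ready does not
change until $z+e$ is treated, since the next layer is not revealed before
then.

We now bound the probability of failure under $\mu$, given the labels revealed
before $z$ is treated, whatever their values. Fix $e$, and put
$U:=G\cup nC_{z,e}(J+2)$ and $T:=n\Theta$, with $\Omega$ and $\Theta$ as above
for $j=j'$. The region $n\Omega\subset U$ is unrevealed. We claim that
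\begin{equation}
\label{eqcross}
\BP[O\con{U}T]\geq1-\eps.
\end{equation}
For $z=0$ this is Lemma \ref{lemsteer}. For $z\neq0$, put
$X:=X_{z-e',e'}(j'+1)$. Since $n$ is large, $X^{2R}\subset n\Xi$, the triple
$(U,O,X)$ is $R$-admissible, and $T$ is disjoint from $X^{2R}$. Readiness of
the incoming corridor gives $\BP[O\con{U}X]\geq1-\delta$. Lemma \ref{lemsteer}
gives the other hypothesis of Lemma \ref{lemextend}, and \eqref{eqcross}
follows.

The corridor $nC_{z,e}(J+2)$ is at distance more than $r$ from
$G\setminus nD_z$, so a chain in $U$ can enter it only from the room. Stopping
such a chain when it first reaches $X_{z,e}(j+1)$, we see that
$\{O\con{U}T\}$ implies $H_e(j+1)$ for all $1\leq j\leq J$. The event
$H_e(j+1)$ is determined once level $j+1$ is revealed. If the corridor is not
ready at level $j$, its conditional probability at that level is below
$1-\delta$. So the probability that the corridor never becomes ready is at most
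$\eps+(1-\delta)^J\leq2\eps$. Hence $z$ is successful with conditional
probability at least $1-4\eps$.

Now let the labels have law $\mu'$, and run the same procedure, still computing
readiness with $\mu$. Treating a point involves a bounded number of new labels.
So if $\mu'$ is close enough to $\mu$, each treated point is successful with
conditional probability at least $1-5\eps$. The set of successful points then
stochastically dominates the cluster of the origin in oriented site percolation
with parameter $1-5\eps$. That cluster is infinite with probability tending to
$1$ as $\eps\downarrow0$; see \cite{Durrett}.

Finally, suppose a corridor is ready at level $j$. Then $H_e(j+1)$ is possible
given the revealed labels. Hence $O$ is already joined, by revealed open
patterns, to a site within distance $r$ of $nC_{z,e}(j+1)$. If infinitely many
points are successful, then $B_m$ therefore meets an infinite cluster of open
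patterns in $\R^2\times[-4n,4n]^{d-2}$. Since $\eps$ was arbitrary, the
proposition follows. \qed

\end{document}
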